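\documentclass{amsproc}
\usepackage{amssymb}
\newcommand{\B}{{\mathcal B}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\Td}{{\rm Td}}
\begin{document}

\title[Projective manifolds in symplectic cobordism]{Projective manifolds
in symplectic cobordism, in the semiclassical limit}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract} A symplectic cobordism class which contains a connected
polarized projective manifold has positive volume and satisfies the Hodge
index inequality. In complex dimension at least seven there is no other
asymptotic restriction. If the inequality is strict, and the symplectic
form is multiplied by any sufficiently large integer, then the class
contains such a manifold. Two components suffice for every class of
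positive volume. An appendix lists some remaining questions.
\end{abstract}

\maketitle

\section*{\bf Introduction}

Ginzburg [6] introduced the cobordism ring $\B_{*}$ of integral symplectic
manifolds, and Morava [13] identified it with $MU_{*}B\T$. An element of
$\B_{2n}$ is thus a system of mixed Chern numbers $c_{I}L^{n-|I|}$,
subject only to congruences. Morava studies these numbers under the
operations $[m](X,L) = (X,L^{\otimes m})$ as $m \to \infty$, and he asks
about the `effective cone' of classes which come from toric varieties. The
broader question is which classes come from projective geometry at all.
I will call a class {\bf projective} if it contains a {\it connected}
smooth complex projective variety with an ample line bundle.

Write $K$ for the canonical class, and put
$$v = L^{n}\;, \quad \kappa = K L^{n-1}\;, \quad q = K^{2}L^{n-2}\;.$$
A projective class has $v>0$, and $\kappa^{2} \geq vq$ by the Hodge index
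theorem. Both conditions are unchanged by $[m]$. The main result is a
converse. \medskip

\noindent {\bf Theorem} {\it Let $n \geq 7$, and let $\xi \in \B_{2n}$
satisfy $v>0$ and $\kappa^{2} > vq$. Then $[m]\xi$ is projective for every
sufficiently large $m$.} \medskip

\noindent All the mixed Chern numbers are prescribed exactly, and no
multiple of the class is taken. The inequality has to be strict. If
$\kappa^{2} = vq$ then $K$ is numerically proportional to $L$, and when
$\kappa \geq 0$ Yau's inequality $2(n+1)c_{2}L^{n-2} \geq nq$ applies
[18]. The theorem shows that nothing of that inequality survives off the
locus $\kappa^{2} = vq$. It also implies that in these dimensions every
prequantized manifold is, after rescaling, symplectically cobordant to a
polarized projective manifold with at most two components.

The unpolarized form of this problem was raised by Hirzebruch [8], after
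Milnor showed that every complex cobordism class contains a possibly
disconnected variety. Lee and Pandharipande [11] computed the group
generated by varieties with line bundles, with no condition of positivity
or connectedness. Koll\'ar and Matsusaka [10] bound the Hilbert polynomial
of a polarized manifold in terms of $v$ and $\kappa$, so some largeness
assumption on $m$ cannot be avoided. On the symplectic side, Halic [7] and
Pasquotto [14] realized all admissible ordinary Chern numbers by connected
manifolds in real dimensions six and eight.

The first section fixes notation. The second shows that when $n \geq 3$,
birational modifications at a point can change all but five of the mixed
Chern numbers in either direction. The third uses this to reduce the
problem to those five numbers. The fourth realizes them by weighted joins
of surfaces; only here is $n \geq 7$ needed. Long sequences of blow-ups
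were used to prescribe a characteristic number by Wilfong [17] and by
Solomadin and Ustinovskiy [16], and to change the signs of Hilbert
coefficients in [4]. The joins are similar to those of Sasakian geometry
[2].

\section*{\bf \S 1 Characteristic numbers}

\noindent {\bf 1.1} Throughout, $n \geq 3$, line bundles are usually
written additively, and pullbacks are suppressed. A polynomial $P$ of
weight $j$ in the Chern classes defines a number $P \cdot L^{n-j}$, said
to have weight $j$. These numbers embed $\B_{2n}$ as a full lattice in a
real vector space
$$V = V_{0} \oplus \dots \oplus V_{n}\;,$$
on which I fix a norm. The operation $[m]$ acts on $V_{j}$ by $m^{n-j}$.
The {\bf leading numbers} $v,\kappa,q$ and $p = p_{1}L^{n-2}$ are
coordinates on $V_{\leq 2} = V_{0} \oplus V_{1} \oplus V_{2}$. They make
sense for real classes $L$ as well. Let
$$\Lambda \subset \B_{2n}$$
be the kernel of the Todd genus $\Td$, and put
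$W = (\Lambda \otimes \R)/V_{\leq 2}$. \bigskip

\noindent {\bf 1.2} `Toric' will mean smooth, projective and toric.
Buchstaber and Ray [3] showed that toric varieties generate $MU_{*}$
additively. Hence toric varieties with a pair of line bundles generate
$MU_{*}B\T^{2}$.

I will also use the following remark on finite differences. Suppose that a
polynomial map $f$ from a lattice of divisor classes to $V$ takes values
in a subgroup $G$ at all (relatively) ample classes. Then all its values
lie in $G$. Indeed, if $A$ is ample, $f(N)$ is an integral combination of
the values $f(N+kA)$ with $k$ large. \bigskip

\noindent {\bf 1.3} Blowing up a submanifold $Z$ of codimension two, with
normal bundle topologically a sum of line bundles $x$ and $y$, changes the
complex cobordism class by an amount $b(Z;x,y)$ which depends only on
$(Z;x,y)$. The next lemma is a version of a known description of the
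kernel of the Todd genus [12, \S 4.4]. \medskip

\noindent {\bf Lemma} {\it The subgroup of $MU_{*}$ generated by the
classes $b(Z;x,y)$, with $Z$ toric, is the kernel of $\Td$ in each
degree.} \medskip

\noindent {\it Proof:} These classes lie in the kernel, since $\Td$ is a
birational invariant. Let $F(x,y) = \sum a_{ik}x^{i}y^{k}$ be the formal
group law of complex cobordism, and let $x,y$ also denote cobordism Euler
classes. We may take $Z$ to be the intersection of two divisors with line
bundles $x$ and $y$. The blow-up is then the zero locus of a section of
the quotient line bundle on $\PP(x \oplus y)$. Quillen's formula [15] for
the Gysin map shows that $b(Z;x,y)$ is the integral over $Z$ of the power
series $h(x,y)/xy$, where
$$h(x,y) = \frac{x}{x -_{F} y} + \frac{y}{y -_{F} x} - 1 \;.$$
By 1.2, our subgroup is the ideal $J$ generated by the coefficients of
$h$.

Substitute $x = F(y,z)$, and write $\bar z$ for the formal inverse of $z$.
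The relation $h=0$ becomes $F(y,z) = z - yz/\bar z$. Thus modulo $J$ the
law is linear in $y$, and by symmetry in $z$. So $a_{ik} \in J$ whenever
$i+k \geq 3$. These elements generate the kernel of $\Td$, because the
$a_{ik}$ generate $MU_{*}$ and $\Td(a_{11}) = -1$. \bigskip

\section*{\bf \S 2 Modifications at a point}

\noindent {\bf 2.1} A {\bf local modification} is a projective birational
morphism $Y \to \C^{n}$, with $Y$ smooth, which is an isomorphism away
from the origin. It is the blow-up of an ideal of finite colength. Let
$\bar Y \to \PP^{n}$ be its compactification. For a divisor $M$ supported
over the origin, put
$$\delta(Y,M) = [\bar Y,M] - [\PP^{n},0] \in \Lambda \;.$$
Given holomorphic coordinates at a point of a projective manifold $X$, we
can insert $Y$ there and obtain a projective manifold $X'$. Computing with
connections which are flat near a small sphere around the point, we find
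$$[X',L+M] = [X,L] + \delta(Y,M) \;.$$
Let $\Sigma$ be the set of classes $\delta(Y,M)$ with $M$ relatively
ample. It is preserved by the operations $[m]$.

If $S$ is toric of dimension $n-1$ and $A$ is ample on $S$, then {\it some
local modification contains $S$ as an exceptional divisor with normal
bundle $-A$.} To see this, note that the fan of the total space of $-A$ is
a regular subdivision of a strictly convex cone. Choose a basis of the
lattice so that the rays of this cone lie in the interior of the positive
orthant. Adjoin the coordinate rays, with very large heights. This gives a
regular subdivision of the orthant which contains the given fan and leaves
the boundary undivided. Now resolve, without changing any smooth cone [5,
Th.\ 11.1.9]. \bigskip

\noindent {\bf 2.2 Proposition} {\it The set $\Sigma$ generates the group
$\Lambda$.} \medskip

\noindent {\it Proof:} Let $G$ be the group generated by $\Sigma$. By 1.2
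it contains $\delta(Y,M)$ for every exceptional $M$, including $M=0$.

Let $Z$ be toric of dimension $n-2$, with a line bundle $y$. It is a
section of $S = \PP(\OO \oplus y)$ with normal bundle $y$. Embed $S$ as in
2.1 and blow up $Z$. This shows that $b(Z;-A|_{Z},y) \in G$ for ample $A$,
and so for every line bundle $A$ on $S$. By 1.3, $G$ contains
$\Lambda \cap MU_{2n}$.

For a line bundle $N$ on a toric variety $S$, regard $S$ as the section
of $P = \PP(\OO \oplus N)$ with normal bundle $N$, and put
$$\epsilon(S,N) = [P,S] - [P,0] \;.$$
All the numbers of this class are computed on $S$, and they are polynomial
in $N$. When $\dim S = n-1$ and $-N$ is ample, the class equals
$\delta(Y,S) - \delta(Y,0)$, with $Y$ as in 2.1. Hence it lies in $G$ for
every $N$. Taking $S = Q \times \PP^{i-1}$, with $Q$ toric, we see that
$G$ contains $MU_{2n-2i} \cdot \epsilon_{i}$, where
$\epsilon_{i} = \epsilon(\PP^{i-1},\OO(-1))$. The volume of $\epsilon_{i}$
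is $\pm 1$, so $1,\epsilon_{1},\epsilon_{2},\dots$ is a basis of
$MU_{*}B\T$ over $MU_{*}$. Thus $G + MU_{2n} = \B_{2n}$, and $G=\Lambda$.
\bigskip

We cannot subtract modifications, so we also need to know that they point
in all directions. The unpolarized case comes first. \medskip

\noindent {\bf 2.3 Lemma} {\it Let $j \geq 3$. If a real linear form $P$
on $MU_{2j}$ is nonnegative on $[\bar Y] - [\PP^{j}]$ for every local
modification of $\C^{j}$, then $P$ is a multiple of $\Td$.} \medskip

\noindent {\it Proof:} Write
$$P(b(Z;x,y)) = \sum_{a,l} \int_{Z} P_{al}\,x^{a}y^{l} \;,$$
where the $P_{al}$ are polynomials of weight $j-2-a-l$ in the Chern
classes of $Z$. By 1.3 it is enough to show that they all vanish. If not,
let $a$ be the largest first index which occurs.

Let $Z$ be a smooth divisor, with normal bundle $y$, in a toric variety
$S$ of dimension $j-1$. Embed $S$ as in 2.1, with normal bundle $x$. Blow
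up $Z \subset S$, then $Z$ in the proper transform of $S$, and so on, $k$
times. The class changes by $\sum_{i<k} b(Z;x-iy,y)$. The value of $P$ on
this sum is a polynomial in $k$ of degree at most $a+1$, and it is bounded
below. From the coefficient of $k^{a+1}$ we get
$$\psi(Z,y) := (-1)^{a} \sum_{l} \int_{Z} P_{al}\,y^{a+l} \geq 0 \;.$$

Let $\psi_{i}y^{i}$ be the nonzero term of $\psi$ of highest degree in
$y$, and suppose that $i \geq 1$. Any toric $Z$ occurs, with any $y$. Take
$Z = Q \times R$, where $R$ is $\PP^{i}$ blown up at a point, and let $y$
be a large multiple of a class $y_{0}$ on $R$. We obtain
$\psi_{i}(Q)\,y_{0}^{i} \geq 0$. Since $y_{0}^{i}$ can have either sign,
$\psi_{i}$ vanishes on all toric $Q$, which is a contradiction.

So $\psi$ is a nonzero linear form on $MU_{2j-4}$. Let
$Z_{i} \subset \PP^{i+1}$ be a smooth quartic. For toric $Q$, the form
$\psi$ is nonnegative on both $Q \times \PP^{i}$ and $Q \times Z_{i}$. The
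Milnor number of $Z_{i}$ is $4(i+2-4^{i}) < 0$. Hence in
$MU_{*} \otimes \Q = \Q[\PP^{1},\PP^{2},\dots]$, the class $Z_{i}$ is a
negative multiple of $\PP^{i}$ modulo $(\PP^{1},\dots,\PP^{i-1})$. By
induction $\psi$ vanishes on the ideal $(\PP^{1},\dots,\PP^{i})$ for every
$i$. Since $j-2>0$, this gives $\psi = 0$, again a contradiction. \bigskip

\noindent {\bf 2.4 Lemma} {\it If $3 \leq j < n$, the number
$\Td_{j}(\bar Y) \cdot M^{n-j}$ takes both signs on local modifications
with $M$ exceptional and relatively nef.} \medskip

\noindent {\it Proof:} Up to a positive factor, this number is the
coefficient of $k^{n-j}$ in $\chi(\bar Y,kM)$. Let $Z \subset \PP^{n-1}$
be a smooth complete intersection of $c$ forms $f_{1},\dots,f_{c}$ of
degree $d$. I will use only $c=1$, and $c=2$ with $d=1$.

Let $Y_{d}$ be the blow-up of the origin. For $e \geq d$, the proper
transform in $Y_{e}$ of the cone over $Z$ meets the newest exceptional
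divisor in a copy of $Z$. Let $Y_{e+1}$ be the blow-up of that copy, with
exceptional divisor $E$. Consider the ideal
$(f_{1},\dots,f_{c}) + {\mathfrak m}^{e}$. In local coordinates on $Y_{d}$
near $Z$ it is $t^{d}(u_{1},\dots,u_{c},t^{e-d})$, and each blow-up
divides the $u$'s by $t$. So the ideal becomes invertible on $Y_{e}$, say
equal to $\OO(M_{e})$, and $M_{e}$ is relatively nef. The same coordinates
show that $M_{e+1} = M_{e}-E$, that $M_{e}$ restricts to $\OO(e)$ on $Z$,
and that $Z$ has normal bundle $N = \OO(e)^{c} \oplus \OO(-1)$ in $Y_{e}$.
Therefore
\begin{align*}
\chi(\bar Y_{e},kM_{e}) - \chi(\bar Y_{e+1},kM_{e+1})
&= \sum_{l<k} \chi(Z,\OO(ke) \otimes {\rm Sym}^{l}N^{*}) \\
&= \sum_{i=1}^{k} (k+1-i)^{c-1} \sum_{l=0}^{i-1} \chi(Z,\OO(ie+l)) \;.
\end{align*}
The coefficient of $k^{n-j}$ here is a polynomial $D(e)$. It suffices to
find two cases in which the leading coefficients of $D$ have opposite
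signs, for we can then sum over $e$.

Put $\sigma_{r} = \sum_{i=1}^{k} i^{r}$. For $2 \leq l \leq r$, the
coefficient of $k^{r+1-l}$ in $\sigma_{r}$ is
$\binom{r+1}{l}B_{l}/(r+1)$. The Bernoulli number $B_{l}$ is nonzero
exactly when $l$ is even. When $c=1$, the double sum is $d/(n-2)!$ times
$$e^{n-2}\sigma_{n-1} + \frac{n-2}{2}\,e^{n-3}
\bigl(\sigma_{n-1} + (n-d-1)\sigma_{n-2}\bigr) + O(e^{n-4}) \;.$$
If $j$ is odd, the leading coefficient of $D$ has the sign of
$(n-d-1)B_{j-1}$, so $d=1$ and $d=n$ give opposite signs. If $j$ is even,
it has the sign of $B_{j}$.

When $c=2$ and $d=1$, the leading term is a positive multiple of
$$e^{n-3}\bigl((k+1)\sigma_{n-2} - \sigma_{n-1}\bigr) \;.$$
For even $j$, the coefficient of $k^{n-j}$ in the bracket is
$(\gamma - \binom{n}{j}/n)B_{j}$. Here $\gamma = \binom{n-1}{j}/(n-1)$ if
$j<n-1$, and $\gamma = 0$ if $j = n-1$. In both cases
$\gamma < \binom{n}{j}/n$, so the sign is that of $-B_{j}$. \bigskip

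\noindent {\bf 2.5 Proposition} {\it The convex cone generated by the
image of $\Sigma$ is all of $W$.} \medskip

\noindent {\it Proof:} Otherwise some nonzero linear form on $W$ is
nonnegative on $\Sigma$. Let $P \cdot L^{n-j}$ be its nonzero part of
lowest weight, so that $j \geq 3$. Applying $[m]$ and letting $m$ grow, we
see that this part is itself nonnegative on $\Sigma$. By continuity it is
nonnegative on $\delta(Y,M)$ whenever $M$ is relatively nef. If $j=n$,
Lemma 2.3 says that it vanishes on $W$, a contradiction.

Suppose that $j<n$. Let $Y'$ be a local modification of $\C^{j}$, the
blow-up of an ideal $I$. Let $Y_{0}$ be the blow-up of the origin of
$\C^{n}$, with exceptional divisor $S$, and put $M = -S$. Choose distinct
linear subspaces $Z_{1},\dots,Z_{N} \subset S$ of dimension $n-j$. Near
its generic point, each $Z_{i}$ is the zero fibre of a smooth map from
$Y_{0}$ to $\C^{j}$. Choose an ideal sheaf, cosupported on
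$\bigcup Z_{i}$, which agrees with the pullback of $I$ near these generic
points. Its blow-up is singular only over a subset of $\bigcup Z_{i}$ of
dimension less than $n-j$. Resolve these singularities to get a local
modification $Y$.

The class $P(\bar Y) - P(\bar Y_{0})$ is supported over $S$. There $M$
agrees with the class of the proper transform of a hyperplane through the
origin. So we may compute its product with $M^{n-j}$ on the proper
transform of a general $j$-plane through the origin. In $\bar Y_{0}$, this
transform meets each $Z_{i}$ transversally in one general point. In
$\bar Y$ it is modified by $Y'$ at those $N$ points. Hence
$$0 \leq P(\bar Y) M^{n-j} = P(\bar Y_{0}) M^{n-j} +
N \cdot P([\bar Y'] - [\PP^{j}]) \;.$$
Since $N$ is arbitrary, Lemma 2.3 shows that $P$ is a multiple of
$\Td_{j}$. Lemma 2.4 then gives $P=0$, a contradiction. \bigskip

\noindent {\bf 2.6} By the two propositions, there are finitely many
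$\delta_{i} = \delta(Y_{i},M_{i})$ in $\Sigma$ which generate $\Lambda$,
and real numbers $\alpha_{i}>0$, such that
$$\delta^{*} = \sum \alpha_{i}\delta_{i} \in V_{\leq 2} \;.$$
The combinations with coefficients between $\alpha_{i}/2$ and
$2\alpha_{i}$ fill a neighbourhood of $\delta^{*}$ in
$\Lambda \otimes \R$. Moreover, if a point of $\Lambda$ is written as a
real combination of the $\delta_{i}$, a bounded change makes the
coefficients integers. So there is an $\eta>0$ with the following property
for large $T$:
$$\zeta \in \Lambda, \;\; \|\zeta - T\delta^{*}\| < 2\eta T
\;\; \Longrightarrow \;\; \zeta = \sum N_{i}\delta_{i}\;, \leqno(*)$$
with positive integers $N_{i} = O(T)$.

\section*{\bf \S 3 Reduction to the leading numbers}

We first check that there is room for many modifications. \medskip

\noindent {\bf 3.1 Lemma} {\it Let $A_{m}$ be line bundles on a projective
manifold $X$, such that $A_{m}/m$ converges to an ample real class. Fix
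finitely many local modifications $(Y_{i},M_{i})$ with $M_{i}$ relatively
ample. Let $s_{i},N_{i}$ be positive integers, depending on $m$, with
$s_{i}N_{i}^{1/n} = o(m)$. Then for large $m$ we can insert $N_{i}$ copies
of $(Y_{i},s_{i}M_{i})$ in $(X,A_{m})$, for all $i$ at once, so that the
resulting line bundle is ample.} \medskip

\noindent {\it Proof:} Let $H$ be very ample on $X$, and choose $b$ so
that each $\OO(b) + M_{i}$ is nef on $\bar Y_{i}$. Put
$g_{i} = \lceil N_{i}^{1/n} \rceil$. General sections of $g_{i}H$ define a
finite map $X \to \PP^{n}$, unramified over the origin, with at least
$N_{i}$ points in that fibre. The fibres for different $i$ can be taken to
be disjoint.

Pulling back $\bar Y_{i}$ inserts $Y_{i}$ at every point of the fibre, and
the sum of $bg_{i}H$ with all the copies of $M_{i}$ is nef. This stays
true if only $N_{i}$ of the points are used, because $-M_{i}$ is
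effective. Our line bundle is therefore the sum of a class which is nef
and ample over $X$, and the pullback of $A_{m} - \sum b s_{i}g_{i}H$. The
latter class is ample for large $m$, so the sum is ample. \bigskip

\noindent {\bf 3.2} Say that a point of $V_{\leq 2}$ is {\bf
$\tau$-attained} if it consists of the leading numbers of a pair $(X,L)$
of the following kind. The manifold $X$ is connected and projective, of
Todd genus $\tau$, and is the blow-up of another manifold at two points.
The class $L$ is real and ample, and its multiplicities at those two
points are different. \medskip

\noindent {\bf Proposition} {\it Let $n \geq 3$, and let $\xi \in V$ have
leading numbers $(v,\kappa,q,p)$. Suppose that $(v,\kappa,q',p')$ is
$\tau$-attained for a set of $(q',p')$ which is dense near $(q,p)$. If
$\xi_{m} \in \B_{2n}$ satisfies
$$\Td(\xi_{m}) = \tau\;, \qquad \xi_{m} = [m]\xi + o(m^{n-2}) \;,$$
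then $\xi_{m}$ is projective for all large $m$.} \medskip

\noindent {\it Proof:} Let $(v^{*},\kappa^{*},q^{*},p^{*})$ be the
coordinates of $\delta^{*}$. For a small $\varepsilon>0$, choose $(X,L)$
as above, with first two numbers exactly $v$ and $\kappa$, and with
leading numbers within $\varepsilon\eta$ of
$(v,\kappa,q-\varepsilon q^{*},p-\varepsilon p^{*})$. Put
$T = \varepsilon m^{n-2}$, and choose line bundles $A_{m} = mL + O(1)$.

The first step is to bring the first two numbers to
$$(m^{n}v - Tv^{*},\; m^{n-1}\kappa - T\kappa^{*}) + o(m^{n-2}) \;.$$
This is done with diminishing ranges, as in Waring's problem. Blowing up a
point with multiplicity $s$ adds $(-s^{n},(n-1)s^{n-1})$ to these two
numbers, and $O(s^{n-2})$ to all the others. Fix $\gamma$ with
$1-1/n < \gamma < 1$, put $\mu_{i} = m^{\gamma^{i}}$, and choose $r$ such
that $\mu_{r}^{n-1} = o(m^{n-2})$. Call the two given points the zeroth
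pair. Blow up $r$ more pairs of points, giving the $i$th pair provisional
multiplicities $\lfloor \mu_{i} \rfloor$ and $2\lfloor \mu_{i} \rfloor$.
The error in the first two numbers is now
$(o(\mu_{0}^{n}),o(\mu_{0}^{n-1}))$.

The map $(s,t) \mapsto (s^{n}+t^{n},s^{n-1}+t^{n-1})$ is a local
diffeomorphism where $s$ and $t$ are positive and distinct. So an error
$(o(\mu_{i}^{n}),o(\mu_{i}^{n-1}))$ can be removed by changing the
multiplicities of the $i$th pair by $o(\mu_{i})$. Rounding them to
integers leaves an error
$$(O(\mu_{i}^{n-1}),O(\mu_{i}^{n-2})) =
(o(\mu_{i+1}^{n}),o(\mu_{i+1}^{n-1})) \;.$$
After treating $i = 0,\dots,r$ in turn, the error is $o(m^{n-2})$.

Let $\xi'_{m}$ be the class of the resulting pair. Its Todd genus is
$\tau$. Its numbers of weight two are $m^{n-2}$ times those of $(X,L)$, up
to $o(m^{n-2})$. Its numbers of higher weight, like those of $\xi_{m}$,
are $o(m^{n-2})$. Hence $(*)$ applies to $\zeta = \xi_{m} - \xi'_{m}$ when
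$m$ is large. Inserting $N_{i}$ copies of $(Y_{i},M_{i})$ now gives a
connected projective manifold in the class $\xi_{m}$.

We changed $A_{m}$ by $o(m)$, added boundedly many points of multiplicity
$o(m)$, and inserted $O(m^{n-2})$ modifications from a fixed finite list.
By 3.1, the points can be placed so that the final line bundle is ample.

\section*{\bf \S 4 Weighted joins}

It remains to attain the leading numbers. The plan is to construct
singular varieties on which $K$ is nearly proportional to $L$, and then to
lower $q$ by blowing up. One surface will carry the Todd genus, and a
second will supply positivity for $K$. \medskip

\noindent {\bf 4.1 Lemma} {\it For any integers $\tau$ and $N>0$ there is
a connected surface $S_{0}$ with an ample class $A$, such that
$\chi(\OO_{S_{0}}) = \tau$ and
$$K \cdot A = A^{2} \equiv 0 \bmod N\;, \qquad
|K^{2}| + |p_{1}| \leq 5A^{2} \;.$$}

\noindent {\it Proof:} Start with a product of two curves with
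$\chi(\OO) = \tau$, and a very ample class $A'$. Put $d = A'^{2}$ and
$k = K \cdot A'$, and let $e$ be a large multiple of $2N$. Blow up
$(e^{2}d - ek)/2 \leq (e-1)^{2}d$ points on a smooth curve in
$|(e-1)A'|$. The proper transform of that curve is nef, so
$A = eA' - \sum E_{i}$ is ample. We have
$A^{2} = K \cdot A = (e^{2}d + ek)/2$. As $e \to \infty$, the ratios
$K^{2}/A^{2}$ and $p_{1}/A^{2}$ tend to $-1$ and $-3$. \bigskip

\noindent {\bf 4.2} The second surface $S_{1}$ will have ample canonical
class $K_{1}$ and $\chi(\OO) = 1$. I will use either a smooth theta
divisor in an abelian threefold, with $K_{1}^{2} = 6$, or Inoue's surface,
with $K_{1}^{2} = 7$ [9]. The latter is a free quotient of a smooth
subvariety of a product of curves, and has ample canonical class, cf.\
[1]. The ratio $\beta = -p_{1}(S_{1})/K_{1}^{2}$ is $1$ in the first case
and $3/7$ in the second.

For any real $\lambda$, the numbers
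$$2y^{2} - \beta x^{2}\;, \qquad x,y>0, \quad x - 2y = \lambda, \quad
\beta \in \{1,3/7\}, \leqno(**)$$
are dense in $\R$. Indeed, as $y \to \infty$ they tend to $-\infty$ for
$\beta = 1$ and to $+\infty$ for $\beta = 3/7$. If $\lambda \leq 0$, both
families tend to $\lambda^{2}/2$ as $x \to 0$. If $\lambda>0$, the first
tends to $-\lambda^{2}$ as $y \to 0$, and the second takes the smaller
value $-3\lambda^{2}$ at $y = 3\lambda$. \bigskip

\noindent {\bf 4.3} Now let $n \geq 7$. Choose positive integers $j,w$ and
a positive rational number $a$ such that $ja$ is an integer. Let $C_{0}$
and $C_{1}$ be the normal affine cones over $(S_{0},A)$ and
$(S_{1},jK_{1})$. Let $\C^{\times}$ act on
$$C_{0} \times C_{1} \times \C^{n-5}$$
with weight $1$ on $C_{0}$, weight $ja$ on $C_{1}$, and weights
$w,w,1,\dots,1$ on the last factor. The quotient of the complement of the
fixed point is a normal projective variety $X_{0}$ of dimension $n$, with
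an ample rational class $H = \OO(1)$. The Hilbert series of the factors
multiply, and comparing their leading poles gives
$$H^{n} = A^{2} \cdot \frac{j^{2}K_{1}^{2}}{(ja)^{3}} \cdot
\frac{1}{w^{2}} = \frac{A^{2}\,K_{1}^{2}}{j\,a^{3}w^{2}} \;.$$

Let $U \subset X_{0}$ be the open set where neither cone coordinate is the
vertex. Its complement has codimension three. It is a $\C^{\times}$-bundle
over the total space of the vector bundle with summands
$wA,wA,A,\dots,A$ on $S_{0} \times S_{1}$. In particular $U$ is smooth,
and any resolution of $X_{0}$ has Todd genus $\tau$. In the rational
cohomology of $U$ we have $A = H$ and $K_{1} = aH$. Writing $K_{0}$ for
the canonical class of $S_{0}$, we obtain
$$K_{U} = K_{0} + (a-2w-n+7)H\;, \qquad
p_{1}(U) = p_{1}(S_{0}) + (2w^{2} - \beta a^{2} + n-7)H^{2} \;.$$
By 4.1, $K_{0}H = H^{2}$, while $K_{0}^{2}$ and $p_{1}(S_{0})$ are bounded
multiples of $H^{2}$. Setting $\ell = a - 2w - n + 8$, we find
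$$K_{U}H = \ell H^{2}\;, \quad K_{U}^{2} = (\ell^{2} + O(1))H^{2}\;, \quad
p_{1}(U) = (2w^{2} - \beta a^{2} + O(1))H^{2} \;,$$
with constants depending only on $n$. A general surface cut out by
multiples of $H$ lies in $U$. So these formulas give the leading numbers
of $H$ on any resolution which is an isomorphism over $U$. \bigskip

\noindent {\bf 4.4 Proposition} {\it Let $n \geq 7$, let $\tau$ be an
integer, and let $v>0$ and $\kappa$ be rational. Then $(v,\kappa,q,p)$ is
$\tau$-attained for a dense set of $(q,p)$ in the half-plane
$vq < \kappa^{2}$.} \medskip

\noindent {\it Proof:} Given $(q,p)$ in this half-plane, put
$$\lambda = \kappa/v\;, \qquad d = \lambda^{2}v - q > 0\;, \qquad
\rho = (p+3d)/v \;.$$
Choose $S_{1}$ and rational $x,y$ as in $(**)$, with
$2y^{2} - \beta x^{2}$ close to $\rho$. Let $t$ be a large integer such
that $w = ty$ is an integer, and put $a = tx + n - 8$, so that
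$\ell = t\lambda$. By 4.1 we can make $A^{2}$ so divisible that
$$j = \frac{t^{n}A^{2}K_{1}^{2}}{v\,a^{3}w^{2}}$$
and $ja$ are both integers. On a resolution $X$ of $X_{0}$, the nef class
$L_{0} = tH$ then has first two numbers exactly $v$ and $\kappa$. Its
other two leading numbers are as close as we like to $q+d$ and $p+3d$.

We must move into the ample cone without losing the exact values of $v$
and $\kappa$. For a real class $L$ of positive volume, put
$$\hat\kappa(L) = (v/L^{n})^{(n-1)/n}\,K L^{n-1} \;.$$
This is the second number of $L$ after its volume is rescaled to $v$. I
claim that $\hat\kappa - \kappa$ takes both signs on nef classes
arbitrarily near $L_{0}$, for a suitable choice of $X$.

At a general point of either component of $X_{0} - U$, the variety $X_{0}$
is transversally a cone over $S_{0}$ or $S_{1}$. Its polarization $A'$ is
a positive multiple of $A$ or $K_{1}$. Choose $X$ so that at these general
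points it replaces the vertex by the zero section. For this it suffices to
replace $C_{0}$ and $C_{1}$ by the total spaces of their line bundles
before taking the quotient, and then to resolve. Let $E$ be an effective
exceptional divisor with $-E$ relatively ample. For small $u>0$ the class
$L_{0} - uE$ is ample. Since $E$ maps to a set of codimension three,
\begin{align*}
(L_{0}-uE)^{n} &= v + O(u^{3}) \;, \\
K(L_{0}-uE)^{n-1} &= \kappa +
\tbinom{n-1}{2}u^{2}\,K E^{2}L_{0}^{n-3} + O(u^{3}) \;.
\end{align*}
On a general threefold cut out by multiples of $H$, the divisor $E$ is
supported on disjoint copies $S$ of $S_{0}$ and $S_{1}$, with normal
bundles $-A'$. For each of them
$$K \cdot S^{2} = -(K_{S} + A') \cdot A' < 0 \;.$$
Thus $\hat\kappa(L_{0}-uE) < \kappa$ for small $u$. Now blow up a point of
$U$, with exceptional divisor $F$. For small $u$ the class $L_{0} - uF$ is
nef, with first two numbers $v - u^{n}$ and $\kappa + (n-1)u^{n-1}$. Thus
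$\hat\kappa(L_{0} - uF) > \kappa$. This proves the claim, on the blown-up
manifold.

Perturbing these two classes, we get a segment of ample classes, as near
$L_{0}$ as we like, at whose ends $\hat\kappa - \kappa$ has opposite
signs. Blow up three more points, with multiplicities
$\theta,2\theta,\theta$. If $\theta$ is small, the segment stays ample and
its leading numbers hardly change. In the third exceptional $\PP^{n-1}$,
choose a smooth hypersurface $Z$ of degree $e$, with $e\theta^{n-2}$ close
to $d$. Blowing up a submanifold $Z$ of codimension two changes the
leading numbers of a pulled-back class $L$ by
$$(0,0,-1,-3)\,L^{n-2}[Z] \;,$$
since a general surface section is blown up at its points of intersection
with $Z$. Here $L^{n-2}[Z] = e\theta^{n-2}$. Blow up $Z$, and subtract a
very small multiple of the new exceptional divisor.

We now have a segment of ample classes with leading numbers close to
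$(v,\kappa,q,p)$, along which $\hat\kappa - \kappa$ still changes sign.
Take a class on it with $\hat\kappa = \kappa$, and rescale its volume to
$v$. The points of multiplicity $\theta$ and $2\theta$ are the two
required in 3.2. \bigskip

\noindent {\bf 4.5 Theorem} {\it Let $n \geq 7$, and let
$\xi \in \B_{2n} \otimes \Q$ satisfy $v>0$ and $\kappa^{2} > vq$. If the
classes $\xi_{m} \in \B_{2n}$ have constant Todd genus, and
$\xi_{m} = [m]\xi + o(m^{n-2})$, then $\xi_{m}$ is projective for all
large $m$.} \medskip

\noindent {\it Proof:} Proposition 4.4 supplies the hypothesis of
Proposition 3.2. \medskip

\noindent The theorem of the introduction is the case $\xi_{m} = [m]\xi$.

\section*{\bf \S 5 Some consequences}

\noindent {\bf 5.1 Corollary} {\it Let $n \geq 7$, and let
$\xi \in \B_{2n}$ have positive volume. For all large $m$, the class
$[m]\xi$ is a sum of two projective classes.} \medskip

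\noindent {\it Proof:} Let $\xi' \in V_{\leq 2}$ have coordinates
$(v/2,N,0,0)$, where $N$ is a large integer. Both $\xi'$ and $\xi - \xi'$
have positive volume and satisfy the strict inequality. Choose
$\xi'_{m} \in \Lambda$ at bounded distance from $[m]\xi'$, and apply 4.5
to $\xi'_{m}$ and to $[m]\xi - \xi'_{m}$. \medskip

\noindent One component is never enough when $\kappa^{2} < vq$. \bigskip

\noindent {\bf 5.2 Corollary} {\it Let $h$ be an integer-valued polynomial
of degree $n \geq 7$ with positive leading coefficient. For all large $m$,
$k \mapsto h(mk)$ is the Hilbert polynomial of a connected polarized
projective manifold.} \medskip

\noindent {\it Proof:} The class of $\PP^{i} \times \PP^{n-i}$, with
$\OO(1)$ on the first factor, has Hilbert polynomial $\binom{k+i}{i}$. So
$h$ is the Hilbert polynomial of some $\xi \in \B_{2n}$. Let $F_{1}$ be
the blow-up of $\PP^{2}$ at a point. Adding
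$([F_{1}] - [\PP^{2}]) \cdot [\PP^{n-2},\OO(1)]$ to $\xi$ lowers $q$ by
one and preserves $h$. We may therefore assume that $\kappa^{2} > vq$, and
apply the theorem. \bigskip

\noindent {\bf 5.3} The results of \S 2 hold for all $n \geq 3$. Forget
the line bundles in $(*)$, so that $\delta^{*}$ maps to zero. We see that
every element of $\Lambda \cap MU_{2n}$ is a sum of classes of local
modifications. Starting from $S_{0} \times \PP^{n-2}$, we obtain a
connected projective manifold in every class of $MU_{2n}$. This is the
unpolarized statement about which Hirzebruch asked. \bigskip

\noindent {\bf Appendix: some questions about effective classes} \bigskip

\noindent {\bf 1} The theorem is false for surfaces. There $c_{1}^{2}$ and
$c_{2}$ are unchanged by $[m]$, and they satisfy
$c_{1}^{2} \leq \max(2c_{2},3c_{2})$. I do not know what happens when
$3 \leq n \leq 6$. By 3.2, a positive answer in any of these dimensions
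would follow from a construction which controls only $v,\kappa,q,p$ and
the Todd genus. \bigskip

\noindent {\bf 2} Morava suggests in the appendix of [13] that no class in
the ideal generated by the symplectic two-torus is toric. This is true,
for the Todd genus vanishes on that ideal, while on a union of toric
manifolds it counts the components. By 5.1, the corresponding statement
for projective manifolds fails as badly as it can. Which further
inequalities describe the toric cone in the semiclassical limit? The proof
of 2.2 uses only toric modifications, but the quartics in 2.3 cannot
simply be omitted, since a toric blow-up always raises the Euler number.

\end{document}
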